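\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\rmd}{\mathrm d}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Wst}{W_{\!\st}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}

\title[Fillings and twistings]{Fillings and twistings of unit cotangent
bundles of simply connected manifolds}
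\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $Q$ be a closed simply connected manifold with $b_2(Q)>0$. We show that
every symplectically aspherical filling of the unit cotangent bundle of $Q$
is simply connected and has the integral cohomology ring of $Q$. The filling
is diffeomorphic to the unit co-disc bundle if $Q$ has odd dimension, more
generally if $\chi(Q)=0$, and also if $Q$ has dimension four.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction\label{sec:intro}}

To what extent does a contact manifold determine its symplectic fillings?
Above dimension four the model answer is the theorem of
Eliashberg--Floer--McDuff \cite[Theorem 1.5]{mcd91} on fillings of the
standard sphere. Barth--Geiges--Zehmisch \cite{bgz} extended it to many
subcritically fillable contact manifolds. The basic critical examples are
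unit cotangent bundles, and for these uniqueness has so far been obtained one
family of base manifolds at a time. This paper proves it for a large class of
base manifolds defined by topological conditions alone.

For a closed connected $n$-manifold $Q$ let
\[
M=ST^*Q
\]
carry the canonical contact structure. A {\bf filling} $(W,\omega)$ of $M$
will be a compact connected strong symplectic filling, and $\Wst=DT^*Q$ is the
{\bf standard filling}. To rule out blow ups one asks that $W$ be
{\bf symplectically aspherical}, which means that $\omega$ vanishes on
$\pi_2W$.

Kwon--Zehmisch \cite{kz} proved for odd-dimensional spheres $Q$ that such a
filling is diffeomorphic to $\Wst$ if it contains a suitable complex
hypersurface. After further work by Kwon--Oba \cite{ko}, this hypothesis was
removed by Bimmermann--Stratmann--Zehmisch \cite{bsz}. Uniqueness up to
diffeomorphism is also known for tori and certain products with tori
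\cite{bgm,gkz}, and by recent work of Zhou \cite{zho26} for exact fillings
when $Q$ is an odd-dimensional real projective space. These proofs use
holomorphic curves that come from the special geometry of $Q$.

The closest result for general $Q$ is Zhou's \cite[Theorem D]{zho21}. For
$n\geq4$ and non-zero Hurewicz map $\pi_2Q\ra H_2Q$ it determines the complex
cohomology of an exact filling with $\pi_1$-injective boundary, and in some
cases its rational homotopy type. It makes two further assumptions on the
unknown filling: that $c_1(W)=0$, and that suitable degree two classes of $M$
extend over $W$. We need neither, and we obtain the diffeomorphism type.

\begin{thm}
\label{thm:main}
Let $Q$ be a closed simply connected manifold with $b_2(Q)>0$, and let
$(W,\omega)$ be a symplectically aspherical filling of $ST^*Q$.
\begin{enumerate}
\item[(i)] $W$ is simply connected, and the rings $H^*(W;\Z)$ and $H^*(Q;\Z)$
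are isomorphic.
\item[(ii)] If $\chi(Q)=0$, in particular if $\dim Q$ is odd, then $W$ is
diffeomorphic to $DT^*Q$.
\item[(iii)] If $\dim Q=4$, then $W$ is diffeomorphic to $DT^*Q$.
\end{enumerate}
\end{thm}

Part (iii) covers all closed simply connected $4$-manifolds other than
homotopy spheres. Part (ii) covers every closed simply connected manifold of
odd dimension $n\geq5$ after one connected sum with $S^2\times S^{n-2}$. For
Stein fillings the argument allows any fundamental group.

\begin{thm}
\label{thm:stein}
Let $Q$ be a closed orientable manifold with $\dim Q\geq4$ and $\chi(Q)=0$
such that $\pi_2Q\ra H_2(Q;\Q)$ is non-zero. Then the interior of every Stein
filling $W$ of $ST^*Q$ is diffeomorphic to $T^*Q$. If the Whitehead group
$\Wh(\pi_1Q)$ vanishes, then $W$ is diffeomorphic to $DT^*Q$.
\end{thm}

Our starting point is Zhou's. Symplectic homology of $\Wst$ vanishes when it
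is twisted by a class of degree two \cite{rit09,afo}, and neck stretching
compares the Floer complexes of two fillings \cite{co,laz,zho21,zho22}. We add
three ingredients. First, without any assumption on $c_1(W)$ the Floer
differential of $W$ equals that of $\Wst$ up to terms that lower the Morse
index of geodesics further. Second, all rational classes of degree two do
extend over $W$ if $Q$ is simply connected. We deduce this from Goodwillie's
theorem \cite{goo} on equivariant homology of free loop spaces, which was
brought into symplectic topology by Viterbo \cite{vit99}, see also
\cite{acf,fp,zha}. Third, we twist over the function field $\F(t)$, where a
multiple of a class is as good as the class itself. A rational extension
therefore controls the cohomology of $W$ in every characteristic.

We do not determine the diffeomorphism type if $\chi(Q)\neq0$ and $n\geq6$.
The case $b_2(Q)=0$, which includes the spheres of dimension at least three,
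is not covered by Theorem \ref{thm:main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{From cohomology to diffeomorphism type\label{sec:top}}

From now on $Q$ is oriented and $n\geq4$. The projection $M\ra Q$ is then an
isomorphism on $\pi_1$, on $\pi_2$, and on $H^k$ for $k\leq n-2$. Let
$Q^{\circ}\subset Q$ be the complement of an open disc. We fix a section $s$
of $M\ra Q$, defined over $Q$ if $\chi(Q)=0$ and over $Q^{\circ}$ otherwise.
Its composition with the inclusion of $M$ into a filling is denoted by $f$.
We say that $W$ has {\bf standard cohomology} if there is a graded ring
isomorphism $H^*(W;\Z)\ra H^*(Q;\Z)$ that agrees with $f^*$ after restriction
to $Q^{\circ}$. The hypotheses of the next proposition will be established in
Section \ref{sec:twistings}.

\begin{prop}
\label{prop:top}
Let $W$ be a filling of $M$.
\begin{enumerate}
\item[(i)] If $\chi(Q)=0$ and $f\co Q\ra W$ is a homotopy equivalence, then
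$\Int W$ is diffeomorphic to $T^*Q$. If also $\Wh(\pi_1Q)=0$, then $W$ is
diffeomorphic to $\Wst$.
\item[(ii)] Let $n=4$, $\pi_1Q=1$ and $b_2(Q)>0$. If $W$ is simply connected
and has standard cohomology, then $W$ is diffeomorphic to $\Wst$.
\end{enumerate}
\end{prop}

\subsection{An $h$-cobordism}

The following argument is the one used in \cite{bgz,kz}.

\begin{lem}
\label{lem:hcob}
Let $g\co Q\ra\Int W$ be an embedding with normal bundle $\nu$. Assume that
$g$ is a homotopy equivalence and that $\pi_1M\ra\pi_1W$ is bijective. Then
$\Int W$ is diffeomorphic to the total space of $\nu$. If $\Wh(\pi_1Q)=0$,
then $W$ is diffeomorphic to the disc bundle $D\nu$.
\end{lem}

\begin{proof}
Put $X=W\setminus\Int D\nu$ and $\pi=\pi_1W$. Since $g(Q)$ has codimension at
least three, $X$ and both of its boundary components have fundamental group
$\pi$. Excision gives $H_*(X,\partial D\nu;\Z\pi)=H_*(W,D\nu;\Z\pi)=0$, and
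duality gives $H_*(X,M;\Z\pi)=0$. So $X$ is an $h$-cobordism of dimension
$2n\geq8$. It is a product if $\Wh(\pi)=0$, see \cite{mil}, and in any case
$X\setminus M$ is a half-open collar of $\partial D\nu$, see \cite{sta}.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop:top} (i)}]
Push $s(Q)$ into a collar of $M$. This collar is also a subset of $T^*Q$,
where $s(Q)$ is isotopic to the zero section. Hence Lemma \ref{lem:hcob}
applies with $\nu\cong T^*Q$.
\end{proof}

\subsection{Identifying the normal bundle in dimension four}

\begin{proof}[{\bf Proof of Proposition \ref{prop:top} (ii)}]
Up to homotopy $Q^{\circ}$ is a wedge of $2$-spheres, and both $Q$ and $W$
arise from it by attaching one $4$-cell. The attaching map is determined by
the cup product on $H^2$. Hence $f$ extends to a homotopy equivalence
$g\co Q\ra W$. By the Whitney trick we may take $g$ to be an embedding into
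$\Int W$. Lemma \ref{lem:hcob} gives $W\cong D\nu$, and we orient $\nu$ so
that this diffeomorphism preserves orientations. By Dold--Whitney \cite{dw}
it suffices to show that $\nu$ and $TQ$ have the same classes $w_2$, $e$ and
$p_1$.

Restriction $H^2(W;\Z)\ra H^2(M;\Z)$ is bijective, so $c_1(W)=0$ and
$w_2(\nu)=w_2(Q)$. The Gysin sequences of the two fibrations of $M$ give
$e(\nu)[Q]=\varepsilon\chi$, where $\varepsilon=\pm1$ and
$\chi=\chi(Q)=2+b_2(Q)$. In $\Wst$ the zero section has self-intersection
$+\chi$.

Consider the closed $8$-manifold $P=W\cup_M(-\Wst)$. The tangent bundles of
the two halves glue to a complex bundle $E$ of rank four, which is stably
isomorphic to $TP$ as a real bundle. We have $H^2(P;\Z)=H^2(M;\Z)$. Therefore
$c_1(E)=0$ and $P$ is spin. Moreover $c_4(E)[P]=\chi(W)-\chi(\Wst)=0$. With
$c_2=c_2(E)$ we get $p_1(P)=-2c_2$ and $p_2(P)=c_2^2$, so that
\[
\varepsilon-1=\sign P=\tfrac{1}{15}\,c_2^2[P]\,,\qquad
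\hat A(P)=\tfrac{1}{240}\,c_2^2[P]\,.
\]
As $\hat A(P)$ is an integer, $\varepsilon=1$ and $c_2^2[P]=0$.

The space $H_4(P;\Q)$ has a basis consisting of $Q'=g(Q)$ and the zero section
$Q$. Their self-intersections are $\chi$ and $-\chi$. Hence
\[
(a\cup a')[P]=\frac{a[Q']\,a'[Q']-a[Q]\,a'[Q]}{\chi}
\]
for $a,a'\in H^4(P;\Q)$. This shows $c_2[Q']=\pm c_2[Q]$, where
$c_2[Q]=-p_1(Q)[Q]=-3\sign Q$. Suppose that the minus sign holds. For
$z\in H^2(P;\Z)=H^2(Q;\Z)$ we have $z^2[Q']=z^2[Q]$ and thus $z^4[P]=0$. The
Dirac operator on $P$ twisted by the line bundle with Chern class $z$ has
index
\[
\tfrac{1}{24}\,(c_2z^2)[P]=\frac{\sign Q\cdot z^2[Q]}{4\chi}\,.
\]
Choose $z,z'$ with $(zz')[Q]=1$ and apply this to $z+z'$, $z$ and $z'$. It
follows that $2\chi$ divides $\sign Q$. Since $|\sign Q|<\chi$, the signature
vanishes. So $c_2[Q']=c_2[Q]$ in all cases. Therefore $g^*p_1(W)=2p_1(Q)$,
and $p_1(\nu)=p_1(Q)$.
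\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Floer complexes via neck stretching\label{sec:floer}}

For the rest of the paper $W$ is a symplectically aspherical filling for
which $\pi_1M\ra\pi_1W$ is injective. This holds in both of our theorems.

\subsection{Action and index}

Choose a metric on $Q$ whose closed geodesics are all non-degenerate, and let
$\alpha$ be the corresponding contact form. After adding a collar and
rescaling, $W$ has a completion $\hat W=W\cup\big([1,\infty)\times M\big)$
with symplectic form $\rmd(r\alpha)$ on the end. The completion of $\Wst$ has
the same end.

We only use contractible orbits. A loop in the end that is contractible in
$\hat W$ bounds a disc in the end. So a surface of genus zero with such
boundary loops closes up to a sphere, and by asphericity its area is given by
Stokes' formula. There are no non-constant holomorphic spheres either. The
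constructions quoted below are usually stated for exact fillings, but they
use exactness inside $W$ only through these two facts.

The orientation of $Q$ trivialises the complex determinant of $T(T^*Q)$, and
hence that of $T\hat W$ over the end. In this trivialisation the
Conley--Zehnder index $\mu(\gamma)$ of a closed Reeb orbit is the Morse index
of the underlying geodesic, see \cite{cm}. In particular
\begin{equation}
\label{eq:positive}
\mu(\gamma)+n-3\geq n-3\geq1\,.
\end{equation}
The obstruction to extending the trivialisation is a class
$c_1(W,M)\in H^2(W,M;\Z)$ about which we assume nothing. The Floer groups of
$W$ are therefore graded only modulo $2$ at first. Those of $\Wst$ are
$\Z$-graded.

\subsection{Symplectic homology\label{sec:sh}}

Let $\F$ be a field and $\K=\F(t)$. Take a class $\sigma\in H^2(W;\Z)$ and a
local system $\LL$ of $\F$-vector spaces on $W$, of any rank. Fix a capping
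disc in the end for each non-constant orbit $x$. In the complex defining
$SH_*(W;\sigma,\LL)$ the orbit $x$ contributes $\K\otimes_{\F}\LL_{x(0)}$. A
Floer solution $v$ acts by parallel transport along $v(\,.\,,0)$ multiplied by
$t^{\sigma(v)}$, where $\sigma$ is evaluated on the sphere obtained by capping
$v$. The restrictions of $\sigma$ and $\LL$ to $M$ extend uniquely over
$\Wst$, and we keep the same letters for these extensions. Let $\Lambda Q$ be
the space of contractible free loops. We use the following standard results.

\begin{enumerate}
\item[(A)] There is a long exact sequence
\[
H^{n-j}(W;\K\otimes\LL)\stackrel{c}{\lra}SH_j(W;\sigma,\LL)\lra
SH^+_j(W;\sigma,\LL)\stackrel{\delta}{\lra}H^{n+1-j}(W;\K\otimes\LL)\,.
\]
For $\LL=\F$ the map $c$ is a unital ring homomorphism from the cup product
to the pair of pants product, see \cite{vit99,rit13}. Parallel transport along
a path on the pair of pants makes $SH_*(W;\sigma,\LL)$ a unital module over
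the ring $SH_*(W;\sigma,\F)$.

\item[(B)] $SH_*(\Wst;\sigma,\F)$ is the homology of $\Lambda Q$ with
coefficients in a local system of rank one over $\K$. Its monodromy along a
loop of loops that sweeps out a torus $T$ is $(-1)^{w_2(T)}t^{\sigma(T)}$,
where $w_2=w_2(Q)$. See \cite{abo}.

\item[(C)] With untwisted rational coefficients there is an $S^1$-equivariant
version of the sequence in (A), see \cite{bo17,zho22}. It consists of
$\Q[u]$-modules, where $u$ has degree $-2$, and its first term is
$H^{n-*}(W;\Q)\otimes U$ with $U=\Q[u,u^{-1}]/u\Q[u]$. If $Q$ is spin, then
$SH^{S^1}_*(\Wst)\cong H^{S^1}_*(\Lambda Q;\Q)$ as $\Q[u]$-modules, and $c$
corresponds to the inclusion of the constant loops. See \cite{vit18,zha}, and
\cite{acf} for its use in this form.
\end{enumerate}

We will consider the following condition on $\F$ and $\sigma$:
\begin{equation}
\label{eq:twist}
(-1)^{w_2(A)}\,t^{\sigma(A)}\neq1\ \text{ in $\K$ for some }
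A\in\pi_2M=\pi_2Q\,.
\end{equation}

\begin{lem}[\cite{rit09,afo}]
\label{lem:vanishing}
If \eqref{eq:twist} holds, then $SH_*(\Wst;\sigma,\LL)=0$ for all $\LL$.
\end{lem}

\begin{proof}
The fibre of $\Lambda Q\ra Q$ is the identity component of the based loop
space. Multiplication by the loop in it that represents $A$ is a homotopy from
the identity to itself. So the monodromy along $A$ acts trivially on the
twisted homology of the fibre. It is a scalar different from $1$, hence this
homology vanishes. The Serre spectral sequence and (B) give the claim for
$\LL=\F$. The general case follows with (A).
\end{proof}

\subsection{A mapping cone\label{sec:cone}}

We use the chain model of \cite[Sections 2 and 3]{zho21}. Fix a Hamiltonian
that vanishes on $W\cup\{r\leq4\}$ and is elsewhere a small time-dependent
perturbation of a strictly convex function of $r$ with unbounded slope. Each
contractible closed Reeb orbit $\gamma$ gives two non-constant orbits, with
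indices $\mu(\gamma)$ and $\mu(\gamma)+1$. We call these indices their
{\bf degrees}. The actions of these orbits have a positive lower bound. They
generate a complex $CF^+$ with homology $SH^+_*$. It is defined with an almost
complex structure $J$ that is independent of time on $W\cup\{r\leq4\}$.

Choose a Morse--Smale pair on $M=\{r=3\}$, and give a critical point of index
$k$ the degree $n-k$. Consider Floer planes that are asymptotic to a
non-constant orbit and whose centre lies on the descending $k$-cell of a
critical point. Counting the rigid ones defines a chain map $\rho$ from $CF^+$
to the Morse cochain complex $C^*(M)$. It induces the composition of $\delta$
with the restriction to $M$. A change of $J$ gives a continuation map that
respects the filtration by period and commutes with $\rho$ up to homotopy.

Let $N=Q^{\circ}$ or, if $\chi(Q)=0$, possibly $N=Q$. Fix a cochain model
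$s^*\co C^*(M)\ra C^*(N)$ of the section, natural in the coefficients. We
denote by
\[
\big(C(W),D\big)\,,\qquad C(W)=CF^+\oplus C^*(N)\,,
\]
the mapping cone of $s^*\rho$. Here $C^k(N)$ has degree $n-k$, so that all
degrees are non-negative. Let $C^b(W)$ be the subcomplex spanned by $C^*(N)$
and the finitely many orbits of period less than $b$. Write $V^b(W)$ for its
homology and $V(W)=\varinjlim V^b(W)$. Up to isomorphism this direct system,
together with the map from $H^*(N)$, does not depend on $J$. There is an exact
sequence
\begin{equation}
\label{eq:les}
SH^+_{j+1}(W)\stackrel{f^*\delta}{\lra}H^{n-j}(N)\lra V_j(W)\lra
SH^+_j(W)\stackrel{f^*\delta}{\lra}H^{n+1-j}(N)\,.
\end{equation}
If $\delta$ is bijective, comparison with the sequence of the pair gives an
isomorphism of vector spaces
\begin{equation}
\label{eq:relative}
V_j(W)\cong H^{n+1-j}(W,N;\K\otimes\LL)\,.
\end{equation}

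The equivariant counterpart over $\Q$ is constructed in
\cite[Sections 3 and 4]{zho22}. The complex is tensored with $U$, and
$x\otimes u^{-i}$ has degree $\deg x+2i$. The differential is $\Q[u]$-linear.
On $C^*(N)\otimes U$ it is the Morse differential. Its other terms of order
$u^i$ count cylinders and planes for a family of Floer data parametrised by a
$2i$-dimensional space of gradient lines in $\C P^{\infty}$. The data are
independent of the parameter on $W\cup\{r\leq4\}$. The sequence
\eqref{eq:les} holds with $H^*(N;\Q)\otimes U$ in place of $H^*(N)$.

\subsection{Comparison with the standard filling\label{sec:comparison}}

As graded vector spaces $C^b(W)$ and $C^b(\Wst)$ coincide. We write $C^b$ for
both, and $D_{\st}$ for the differential of $\Wst$, which has degree $-1$.

Let $J_{\ell}$, $\ell\in\N$, be almost complex structures on the two
completions that agree on the common end and are cylindrical on
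$\{1\leq r\leq4\}$. We require that they make $\{1\leq r\leq2\}$ a neck of
length $\ell$ and are independent of $\ell$ elsewhere. As $\ell\ra\infty$ the
end converges to the symplectisation $(0,\infty)\times M$. A generic
perturbation near the non-constant orbits makes all solutions regular. This
can be done simultaneously for both fillings, for all $\ell$, and for the
solutions with negative punctures in the symplectisation.

\begin{lem}
\label{lem:comparison}
Fix $b$. In the equivariant case restrict also to elements whose degree is at
most some fixed number. For $\ell$ sufficiently large we have
\[
D=D_{\st}+R\qquad\text{on }C^b\,,
\]
where $R$ lowers the degree by at least $3$. If $H^2(W,M;\Q)=0$, then $R=0$.
\end{lem}

\begin{proof}
Only finitely many pairs of an input orbit and an output are involved, the
output being an orbit or a critical point on $M$. Let $e$ be the degree of the
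input minus that of the output. We claim that for $e\leq1$ and large $\ell$ no
solution joining them meets $W$, whatever its Fredholm index in $\hat W$.

Otherwise there are such solutions for a sequence $\ell\ra\infty$. Their
energy is bounded by Stokes' formula. We apply the compactness theorem of
\cite{behwz} to Floer's equation as in \cite[Section 9.5]{co},
\cite[Section 3]{zho21} and \cite[Section 4]{zho22}. A subsequence converges
to a building of genus zero. Its top level lies in the symplectisation and has
negative punctures at Reeb orbits $\gamma_1,\ldots,\gamma_p$. Here $p\geq1$,
because the solutions cross the neck.

Negative punctures contribute nothing to the energy with respect to
$\rmd(r\alpha)$. A component of the top level that has a non-constant
Hamiltonian orbit as output but has no input would therefore have negative
energy. (In the equivariant case the energy identity has an error term, which
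is small compared with the action of any such orbit.) A component without
Hamiltonian ends is constant. So the top level is one broken trajectory with
$p$ punctures, leading from the given input to the given output. In the case
of planes the centre stays in $\{r=3\}$, and the constraint on it passes to
the last plane of this trajectory.

An unbroken non-trivial piece with degree difference $e'$ lies, modulo
translation, in a manifold of dimension
\[
e'-1-\sum\big(\mu(\gamma_i)+n-3\big)\,,
\]
where the sum runs over its punctures. All these numbers are non-negative.
Adding them and using \eqref{eq:positive} we get $e\geq1+p(n-3)\geq2$. This
contradiction proves the claim. The lower levels, and with them $c_1(W,M)$,
have played no role.

The claim applies to $\Wst$ as well. For $e\leq1$ both fillings therefore have
the same solutions, all of which lie in the common end. Their indices, signs
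and weights are computed there, so the corresponding entries of $D$ and
$D_{\st}$ agree. Finally, a rigid solution $v$ in $\hat W$ satisfies
$e=1-2c_1(W,M)[v]$. So $e$ is odd, and $e=1$ if $c_1(W,M)$ is torsion.
\end{proof}

\begin{rem}
\label{rem:descent}
We will use the lemma through the following {\bf descent step}. Let $b<b'$,
and choose $\ell$ as in the lemma for $b'$. Let $z\in C^b$ be a $D$-cycle all
of whose components have degree at most $j$. Its component $z_j$ of degree $j$
is then a $D_{\st}$-cycle. If $z_j=D_{\st}y$ with $y\in C^{b'}$ of degree
$j+1$, then $z-Dy$ has degree at most $j-1$. A cycle of negative degree is
zero.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Twistings\label{sec:twistings}}

\subsection{Definition}

A {\bf twisting} of the filling $W$ is a class $\sigma\in H^2(W;\Z)$ that does
not vanish on the image of $\pi_2M$. A twisting satisfies \eqref{eq:twist} for
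every field $\F$, however divisible it may be.

\subsection{Killing the unit}

\begin{prop}
\label{prop:twisted}
Suppose that $\F$ and $\sigma$ satisfy \eqref{eq:twist}. If $\chi(Q)\neq0$,
assume that $Q$ is simply connected.
\begin{enumerate}
\item[(i)] $f$ is $\pi_1$-surjective, and $\delta$ is bijective for all $\LL$.
\item[(ii)] If $\chi(Q)=0$, then $f^*\co H^*(W;\LL)\ra H^*(Q;f^*\LL)$ is
bijective for all $\LL$.
\item[(iii)] If $\chi(Q)\neq0$, then $f^*\co H^*(W;\F)\ra H^*(Q^{\circ};\F)$
is onto in even degrees, and its kernel has dimension at most one.
\end{enumerate}
\end{prop}

\begin{proof}
Take $N=Q$ if $\chi(Q)=0$ and $N=Q^{\circ}$ otherwise. By Lemma
\ref{lem:vanishing} and \eqref{eq:relative},
$V_j(\Wst)\cong H^{n+1-j}(Q,N;\K\otimes\LL)$. We claim that for each $b$ there
is $b^+>b$ such that
\[
V^b_j(\Wst)\lra V^{b^+}_j(\Wst)
\]
vanishes for all $j$ and $\LL$, unless $\chi(Q)\neq0$ and $j=1$. In this
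exceptional case we claim that the map has rank at most one for $\LL=\F$.

If $\chi(Q)\neq0$, then $\LL$ is trivial on $\Wst$. The claim holds because
$C^b$ is finite-dimensional for $\LL=\F$. If $\chi(Q)=0$, take first the
regular representation $\F[\pi_1Q]$ as coefficients on $\Wst$. Then $C^b$ is a
finitely generated free complex over $\K[\pi_1Q]$ inside an acyclic complex.
The inclusion is null-homotopic, and a null-homotopy takes values in some
$C^{b^+}$. Tensoring over $\F[\pi_1Q]$ gives the claim for all $\LL$.

Given $b$, let $d$ be the largest degree that occurs in $C^b$. Define $b'$ by
applying $b\mapsto b^+$ exactly $d+1$ times, and choose $\ell$ as in Lemma
\ref{lem:comparison} for $b'$. If $\chi(Q)=0$, then $d+1$ descent steps show
that every $D$-cycle in $C^b$ bounds in $C^{b'}$. Hence
\[
V(W)=0\,.
\]
If $\chi(Q)\neq0$, the same holds for cycles of even degree, because descent
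preserves parity. A cycle of odd degree descends to degree one in at most
$d-1$ steps. If $\LL=\F$, any two cycles obtained in this way have a
non-trivial linear combination to which one more step applies. Hence
\[
V_{\mathrm{even}}(W)=0\,,\qquad\text{and}\qquad
\dim_{\K}V_{\mathrm{odd}}(W)\leq1\quad\text{for }\LL=\F\,.
\]

If $\chi(Q)\neq0$, then $n$ is even. So in both cases \eqref{eq:les} shows
that $H^0(N;\K\otimes\LL)$ lies in the image of $f^*\delta$. Apply this to the
permutation module $\LL=\F[\pi_1W/f_{\#}\pi_1N]$. The trivial coset is a class
in $H^0(N;\K\otimes\LL)$. It extends over $W$ and so is fixed by $\pi_1W$.
Therefore $f$ is $\pi_1$-surjective.

Now take $\LL=\F$. The image of $\delta$ contains a class $1+a$, where $a$ is
a sum of classes of positive degree. This class is invertible in $H^*(W;\K)$
and is mapped to zero by the unital ring homomorphism $c$. Thus
$SH_*(W;\sigma,\F)=0$. By (A), $\delta$ is bijective for all $\LL$. Parts (ii)
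and (iii) now follow from \eqref{eq:les} and our computation of $V(W)$, since
cohomology with coefficients in $\K\otimes\LL$ arises from that with
coefficients in $\LL$ by extension of scalars.
\end{proof}

\subsection{Existence of twistings}

\begin{prop}
\label{prop:existence}
If $Q$ is simply connected, then $H^2(W;\Q)\ra H^2(M;\Q)$ is onto. In
particular, $W$ admits a twisting if $b_2(Q)>0$.
\end{prop}

\begin{proof}
The second statement follows from the first by clearing denominators, as
$\pi_2M=H_2(M;\Z)$. For the first we must show that
$f^*\co H^2(W;\Q)\ra H^2(Q^{\circ};\Q)$ is onto. If $Q$ is not spin, then
$\F=\Q$ and $\sigma=0$ satisfy \eqref{eq:twist}, and Proposition
\ref{prop:twisted} applies. So let $Q$ be spin. We use the equivariant complex
with $N=Q^{\circ}$.

Call a graded $\Q[u]$-module $E$ {\bf evanescent} if for every $j$ there is an
$m$ such that $u^m\co E_{j+2m}\ra E_j$ vanishes. This property passes to
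submodules, quotients and extensions. Goodwillie's theorem \cite{goo} says
that for simply connected $Q$ the inclusion of a constant loop induces an
isomorphism
\[
u^{-1}H^*_{S^1}(\Lambda Q;\Q)\cong\Q[u,u^{-1}]\,.
\]
So each of the finite-dimensional spaces $H^j_{S^1}(\Lambda Q,\pt;\Q)$ is
annihilated by a power of $u$. Dually, $H_*^{S^1}(\Lambda Q,\pt;\Q)$ is
evanescent.

Consider the standard filling. Put $B=H^*(Q;\Q)\otimes U$ and
$B_0=H^n(Q;\Q)\otimes U$, so that $f^*$ is the projection $B\ra B/B_0$. By (C)
the map $c$ is injective on $B_0$, and
$SH_*^{S^1}(\Wst)/c(B_0)\cong H_*^{S^1}(\Lambda Q,\pt;\Q)$. The cokernel of
$f^*\delta$ is $c(B)/c(B_0)$, and its kernel is $SH_*^{S^1}(\Wst)/c(B)$. Both
are evanescent. By \eqref{eq:les} so is $V(\Wst)$.

Put $m_{-1}=0$. For $j=0,\ldots,n-2$ choose inductively $m_j\geq m_{j-1}$ such
that $u^{m_j-m_{j-1}}$ vanishes on $V_{j+2m_j}(\Wst)$. The spaces $V^b(\Wst)$
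are finite-dimensional in each degree. So we can next choose levels
$b_{n-2}<\ldots<b_0<b_{-1}$ such that the maps
\begin{equation}
\label{eq:nilpotent}
u^{m_j-m_{j-1}}\co V^{b_j}_{j+2m_j}(\Wst)\lra
V^{b_{j-1}}_{j+2m_{j-1}}(\Wst)
\end{equation}
vanish. These choices depend on the standard filling only. Finally choose
$\ell$ as in Lemma \ref{lem:comparison} for the level $b_{-1}$ and for degrees
up to $n-1+2m_{n-2}$.

Let $a\in C^2(Q^{\circ};\Q)$ be a cocycle. We construct $D$-cycles
$z^j\in C^{b_j}$ of degree at most $j+2m_j$, beginning with
$z^{n-2}=a\otimes u^{-m_{n-2}}$. Given $z^j$, its component of degree $j+2m_j$
is a $D_{\st}$-cycle. Since \eqref{eq:nilpotent} vanishes, the descent step
applies to $u^{m_j-m_{j-1}}z^j$. It yields a $D$-homologous cycle
$z^{j-1}\in C^{b_{j-1}}$ of degree at most $j-1+2m_{j-1}$. The last cycle
$z^{-1}$ has negative degree and is zero. As $D$ commutes with $u$, it follows
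that
\[
a\otimes1=u^{m_{n-2}}z^{n-2}
\]
is a $D$-boundary. By \eqref{eq:les} the class $[a]\otimes1$ lies in the image
of $f^*\delta$ for the filling $W$. Hence $[a]\in f^*H^2(W;\Q)$.
\end{proof}

\subsection{The top cell}

\begin{prop}
\label{prop:ring}
Let $Q$ be simply connected with $\chi(Q)\neq0$. If $W$ admits a twisting
$\sigma$, then $W$ has standard cohomology.
\end{prop}

We prove this in three steps, with $N=Q^{\circ}$ and $\LL=\F$. Products on
fillings were compared by a related method in \cite{zho23}.

\subsubsection{Cohomology groups}
Let $I^k$ be the kernel of $H^k(W;\Q)\ra H^k(M;\Q)$. By
Poincar\'e--Lefschetz duality $I^k$ is dual to $I^{2n-k}$. All $I^k$ lie in
the kernel of $f^*$, which has dimension at most one by Proposition
\ref{prop:twisted}. So $I^k=0$ for $k\neq n$. As $H^1(M;\Q)=0$, we get
$H^2(W,M;\Q)=I^2=0$.

The Floer groups of $W$ are therefore $\Z$-graded. For each field $\F$ and
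each $b$, Lemma \ref{lem:comparison} now identifies $C^b(W)$ with $C^b(\Wst)$
as filtered graded complexes. The maps in the two direct systems have the same
ranks, so $\dim V_j(W)=\dim V_j(\Wst)$. By \eqref{eq:relative} the spaces
$H^k(W,Q^{\circ};\F)$ and $H^k(Q,Q^{\circ};\F)$ have the same dimension for
all $k$ and $\F$. Thus $H^*(W,Q^{\circ};\Z)$ is $\Z$, concentrated in degree
$n$. Since $H^k(Q^{\circ};\Z)=0$ for $k\geq n-1$, the map $f^*$ identifies
$H^k(W;\Z)$ with $H^k(Q;\Z)$ for $k<n$. Moreover $H^n(W;\Z)\cong\Z$, and the
higher groups vanish.

Products with values in degrees less than $n$ correspond under $f^*$. It
remains to show that the two cup products
\[
\phi_W,\,\phi_Q\co\bigoplus_{k=2}^{n-2}H^k(Q;\Z)\otimes H^{n-k}(Q;\Z)\lra\Z
\]
agree up to one overall sign.

\subsubsection{Cap products}
Let $a\in H^k(Q;\Z)$ with $2\leq k\leq n-2$. The corresponding classes on $W$
and $\Wst$ agree on $M$. Represent them by generic locally finite cycles of
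codimension $k$ in the completions that coincide and are cylindrical on the
end. Count the Floer cylinders $v$ with degree difference $k$ for which
$v(0,0)$ lies on the cycle. This defines the usual cap product
$x\mapsto a\cdot x$ on $SH^+_*$, which respects the filtration by period. On
constant orbits the cap product is the cup product, so
$\delta(a\cdot x)=a\cup\delta x$ up to the Koszul sign.

For given $b$ and large $\ell$ these cylinders do not meet the filling.
Otherwise we obtain a top level with $p\geq1$ punctures as in the proof of
Lemma \ref{lem:comparison}. If $(0,0)$ is not a puncture, the constraint
persists, and the expected dimensions of the pieces add up to at most
$k-k-p(n-3)<0$. If $(0,0)$ is a puncture, then the position of this puncture
is fixed, and they add up to at most $k-2-p(n-3)<0$. Both cases contradict
regularity. So the cap products of the two fillings agree below the level $b$.

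\subsubsection{Cup products}
Fix a field $\F$ and an element $\theta=\sum a_i\otimes a_i'$ of the direct
sum above. Choose $b$ such that for $\Wst$ the unit lies in
$\delta(SH^{+,b}_{n+1})$. For both fillings $\delta$ is injective on $SH^+_*$.
So there is $b'>b$ such that, for both fillings, the kernel of $\delta$ on
$SH^{+,b}_*$ is the kernel of $SH^{+,b}_*\ra SH^{+,b'}_*$. Choose $\ell$ so
large that the complexes, the maps $\rho$ and the cap products with the $a_i$
and $a_i'$ agree below the level $b'$.

Take $x\in SH^{+,b}_{n+1}$ with $f^*\delta x=1$. Then $\delta x=1$ for both
fillings. Put $y=\sum a_i\cdot(a_i'\cdot x)$. Up to sign, $\delta y$ is
$\phi_W(\theta)$ for one filling and $\phi_Q(\theta)$ for the other. Each of
these integers therefore vanishes in $\F$ precisely if $y$ maps to zero in
$SH^{+,b'}_*$.

The map $\phi_Q$ is onto by Poincar\'e duality, because $b_2(Q)>0$. Taking
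$\F=\Q$ we find that $\phi_W=m\,\phi_Q$ for an integer $m\neq0$. Taking finite
fields we find that no prime divides $m$. Hence $m=\pm1$, which proves
Proposition \ref{prop:ring}.
\qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:stein}}

Suppose first that $\chi(Q)=0$ and that $W$ admits a twisting. By our standing
assumption and Proposition \ref{prop:twisted} (i), the map $f\co Q\ra W$ is
bijective on $\pi_1$. Apply Proposition \ref{prop:twisted} (ii) to the dual of
the regular representation $\F[\pi_1W]$. It shows that the lift of $f$ to the
universal covers is a homology isomorphism over every field, and hence over
$\Z$. So $f$ is a homotopy equivalence, and Proposition \ref{prop:top} (i)
applies.

A Stein filling is obtained from a collar of $M$ by attaching handles of index
at least $n\geq4$. The inclusion of $M$ is thus bijective on $\pi_1$ and on
$H^2$. Under the hypotheses of Theorem \ref{thm:stein} a twisting therefore
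exists, and that theorem follows.

In Theorem \ref{thm:main} the only case with $n<4$ is $Q=S^2$, which is due to
McDuff \cite{mcd90}. For $n\geq4$ Proposition \ref{prop:existence} provides a
twisting. If $\chi(Q)=0$, the first paragraph proves (i) and (ii). If
$\chi(Q)\neq0$, then $W$ is simply connected by Proposition
\ref{prop:twisted} and has standard cohomology by Proposition
\ref{prop:ring}. This proves (i), and Proposition \ref{prop:top} (ii) gives
(iii).
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{99}

\bibitem{abo}
M. Abouzaid, Symplectic cohomology and Viterbo's theorem, in:
\emph{Free loop spaces in geometry and topology}, IRMA Lect. Math. Theor.
Phys. {\bf 24}, Eur. Math. Soc. (2015), 271--485.

\bibitem{acf}
P. Albers, K. Cieliebak, U. Frauenfelder, Symplectic Tate homology,
\emph{Proc. Lond. Math. Soc.} {\bf 112} (2016), 169--205.

\bibitem{afo}
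P. Albers, U. Frauenfelder, A. Oancea, Local systems on the free loop space
and finiteness of the Hofer--Zehnder capacity,
\emph{Math. Ann.} {\bf 367} (2017), 1403--1428.

\bibitem{bgz}
K. Barth, H. Geiges, K. Zehmisch, The diffeomorphism type of symplectic
fillings, \emph{J. Symplectic Geom.} {\bf 17} (2019), 929--971.

\bibitem{bsz}
J. Bimmermann, B. Stratmann, K. Zehmisch, Fitting without fittings,
arXiv:2506.07525.

\bibitem{behwz}
F. Bourgeois, Ya. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder, Compactness
results in symplectic field theory, \emph{Geom. Topol.} {\bf 7} (2003),
799--888.

\bibitem{bo17}
F. Bourgeois, A. Oancea, $S^1$-equivariant symplectic homology and linearized
contact homology, \emph{Int. Math. Res. Not.} (2017), 3849--3937.

\bibitem{bgm}
J. Bowden, F. Gironella, A. Moreno, Bourgeois contact structures: tightness,
fillability and applications, \emph{Invent. Math.} {\bf 230} (2022), 713--765.

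\bibitem{cm}
K. Cieliebak, K. Mohnke, Punctured holomorphic curves and Lagrangian
embeddings, \emph{Invent. Math.} {\bf 212} (2018), 213--295.

\bibitem{co}
K. Cieliebak, A. Oancea, Symplectic homology and the Eilenberg--Steenrod
axioms, \emph{Algebr. Geom. Topol.} {\bf 18} (2018), 1953--2130.

\bibitem{dw}
A. Dold, H. Whitney, Classification of oriented sphere bundles over a
$4$-complex, \emph{Ann. of Math.} {\bf 69} (1959), 667--677.

\bibitem{fp}
U. Frauenfelder, A. Pajitnov, Finiteness of $\pi_1$-sensitive Hofer--Zehnder
capacity and equivariant loop space homology, arXiv:1603.05793.

\bibitem{gkz}
H. Geiges, M. Kwon, K. Zehmisch, Diffeomorphism type of symplectic fillings of
unit cotangent bundles, arXiv:1909.13586.

\bibitem{goo}
T. G. Goodwillie, Cyclic homology, derivations, and the free loopspace,
\emph{Topology} {\bf 24} (1985), 187--215.

\bibitem{ko}
M. Kwon, T. Oba, Symplectic fillings of unit cotangent bundles of spheres and
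applications, \emph{Adv. Math.} {\bf 486} (2026), 110748.

\bibitem{kz}
M. Kwon, K. Zehmisch, Fillings and fittings of unit cotangent bundles of
odd-dimensional spheres, arXiv:1811.07617.

\bibitem{laz}
O. Lazarev, Contact manifolds with flexible fillings,
\emph{Geom. Funct. Anal.} {\bf 30} (2020), 188--254.

\bibitem{mcd90}
D. McDuff, The structure of rational and ruled symplectic $4$-manifolds,
\emph{J. Amer. Math. Soc.} {\bf 3} (1990), 679--712.

\bibitem{mcd91}
D. McDuff, Symplectic manifolds with contact type boundaries,
\emph{Invent. Math.} {\bf 103} (1991), 651--671.

\bibitem{mil}
J. Milnor, Whitehead torsion, \emph{Bull. Amer. Math. Soc.} {\bf 72} (1966),
358--426.

\bibitem{rit09}
A. F. Ritter, Novikov-symplectic cohomology and exact Lagrangian embeddings,
\emph{Geom. Topol.} {\bf 13} (2009), 943--978.

\bibitem{rit13}
A. F. Ritter, Topological quantum field theory structure on symplectic
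cohomology, \emph{J. Topol.} {\bf 6} (2013), 391--489.

\bibitem{sta}
J. Stallings, On infinite processes leading to differentiability in the
complement of a point, in: \emph{Differential and combinatorial topology},
Princeton Univ. Press (1965), 245--254.

\bibitem{vit99}
C. Viterbo, Functors and computations in Floer homology with applications I,
\emph{Geom. Funct. Anal.} {\bf 9} (1999), 985--1033.

\bibitem{vit18}
C. Viterbo, Functors and computations in Floer homology with applications II,
arXiv:1805.01316.

\bibitem{zha}
J. Zhao, \emph{Periodic symplectic cohomologies and obstructions to exact
Lagrangian immersions}, Ph.D. thesis, Columbia University (2016).

\bibitem{zho21}
Z. Zhou, Symplectic fillings of asymptotically dynamically convex manifolds I,
\emph{J. Topol.} {\bf 14} (2021), 112--182.

\bibitem{zho22}
Z. Zhou, Symplectic fillings of asymptotically dynamically convex manifolds
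II -- $k$-dilations, \emph{Adv. Math.} {\bf 406} (2022), 108522.

\bibitem{zho23}
Z. Zhou, On the cohomology ring of symplectic fillings, arXiv:1902.06360.

\bibitem{zho26}
Z. Zhou, Symplectic $\mathbb{CP}^n$ recognition and filling rigidity via
Rabinowitz Floer homology, arXiv:2611.23833.

\end{thebibliography}

\end{document}
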